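\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}

\title[Anisotropic elastic inverse scattering]{Rigidity and local determination of an anisotropic medium in elastic inverse scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the scattering of elastic plane waves by a smooth, fully anisotropic inclusion in a homogeneous isotropic background. We prove that the nonlinear forward map is injective near the background. We also prove that a medium with the same data as the background is the background, with no smallness, symmetry or geometric assumption. Eight incident waves are enough for this if the fastest wave mode is simple. For the linearized problem six incident waves are enough, and five never are.
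\end{abstract}

\maketitle

\section{Introduction}

Small displacements of a solid with density $\rho$ and stiffness tensor $\bC=(c_{ijk\ell})$ obey
\begin{equation}\label{EW}
Pu:=\rho\,\partial_t^2u-Lu=0\quad\text{in }\R^3\times\R,\qquad Lu=\nabla\cdot(\bC\eps(u)),
\end{equation}
where $\eps(u)$ is the symmetric gradient. Write $a\odot b=\frac12(a\otimes b+b\otimes a)$ and $\bC[E,F]=c_{ijk\ell}E_{ij}F_{k\ell}$. Products of complex vectors and matrices are always bilinear. The Christoffel matrix is given by $\Gamma(x,\xi)a=\bC(a\odot\xi)\xi$.

By a \emph{medium} we mean a smooth pair $(\bC,\rho)$ such that $\rho>0$, $c_{ijk\ell}=c_{jik\ell}=c_{k\ell ij}$, and $\bC[E,E]>0$ for real symmetric $E\ne0$. Outside a compact subset of $\Omega=\{|x|<1\}$ it must equal $(\bC_0,1)$, where $\bC_0$ is isotropic with constant Lam\'e parameters $\lambda,\mu$. We choose the unit of time so that the background speeds are $c_p=\sqrt{\lambda+2\mu}=1$ and $c_s=\sqrt\mu<1$. Thus $\Gamma_0(\xi)=\mu|\xi|^2I+(1-\mu)\xi\otimes\xi$.

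An incident wave $(\theta,\alpha)$, with $\theta,\alpha\in\mathbb S^2$, is
\[
u_0=\alpha H(t-\theta\cdot x/c),
\]
where $H$ is the Heaviside function. Either $\alpha=\theta$ and $c=1$ (a $P$-wave), or $\alpha\perp\theta$ and $c=c_s$ (an $S$-wave). Let $U\in C(\R;L^2_{\rm loc})$ solve \eqref{EW} with $U=u_0$ for $t\ll0$. The forward map is
\[
\cA\colon(\bC,\rho)\mapsto\big\{U(\cdot,\cdot;\theta,\alpha)|_{\Omega^c\times(-\infty,T]}\big\}_{(\theta,\alpha)} .
\]
We say that a wave is \emph{not scattered} if $U=u_0$ in $\Omega^c\times(-\infty,T]$.

For isotropic media much is known about the related boundary value problems; see \cite{Rac} and the recent uniqueness results \cite{OAI,DDDZ}. Ilmavirta, Saksala and Yan \cite{ISY} proved that an isotropic medium with the Dirichlet-to-Neumann map of a homogeneous one is homogeneous. For anisotropic media there are results for piecewise analytic coefficients \cite{HNZ}, for travel times of a disjoint mode \cite{MR}, and for generic boundary values \cite{ISSW}. The last paper also recalls the conjecture of generic interior uniqueness.

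The closest work is that of Lassas, Ma, Oksanen, Salo and Zhai \cite{LMOSZ}. Their main theorem states that the derivative $\cA'[\bC_0,1]$ is injective, using the nine waves $(e_i,e_j)$. For the nonlinear map they obtain rigidity and stability for small \emph{isotropic} perturbations. We first give the sharp form of their main theorem.

\begin{theorem}\label{thm1}
Let $T>3/c_s$. If $\cA'[\bC_0,1](\dot\bC,\dot\rho)$ vanishes for the six waves
\[
(e_1,e_1),\ (e_2,e_2),\ (e_3,e_3),\ (e_1,e_2),\ (e_2,e_3),\ (e_3,e_1),
\]
then $(\dot\bC,\dot\rho)=0$. No five waves have this property.
\end{theorem}

Our main results concern $\cA$ itself, with all $22$ parameters unknown. Fix directions $\theta_1,\dots,\theta_7$ as follows. The first four lie in a plane, and no two of them are parallel or orthogonal. The last three are linearly independent, and none is parallel or orthogonal to that plane. For example, normalize $(1,j,0)$, $j=0,1,2,3$, and $(1,0,1)$, $(0,1,1)$, $(1,1,1)$.

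\begin{theorem}\label{thm2}
Let $T>3/c_s$, and let $(\bC,\rho)$ be a medium that does not scatter some $S$-wave. Assume one of the following.
\begin{enumerate}
\item[(a)] The $P$-waves with directions in some nonempty open subset of $\mathbb S^2$ are not scattered.
\item[(b)] The $P$-waves with directions $\theta_1,\dots,\theta_7$ are not scattered, and the largest eigenvalue of $\Gamma(x,\xi)$ is simple for all $x$ and all $\xi\neq0$.
\end{enumerate}
Then $(\bC,\rho)=(\bC_0,1)$.
\end{theorem}

Part (a) assumes nothing about the medium, and $T$ does not depend on it. The eigenvalue condition in (b) holds for all isotropic media and for all media near them. The $S$-wave cannot be omitted. With $\epsilon_{ijk}$ the alternating symbol and $\beta\in C_c^\infty(\Omega)$, define
\begin{equation}\label{Cbeta}
\bC_\beta[E,F]=\bC_0[E,F]+\epsilon_{ikm}\epsilon_{j\ell n}E_{ij}F_{k\ell}\,\partial_m\partial_n\beta
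\end{equation}
for symmetric $E,F$. We show that the media which scatter no $P$-wave are exactly those of the form $(\bC_\beta,1)$. Homogeneous anisotropic materials carrying longitudinal waves in all directions were already known; see \cite{Ting}.

In the last theorem both media are unknown.

\begin{theorem}\label{thm3}
There are $T,\epsilon>0$ and $m\in\mathbb N$, depending only on the background, such that $\cA$ is injective on the set of media with $\|(\bC-\bC_0,\rho-1)\|_{C^m}<\epsilon$.
\end{theorem}

We do not prove that $\cA$ is injective on the set of all media. We also do not know whether the eigenvalue condition in Theorem \ref{thm2}(b) can be removed, or whether the least number of waves there is six, seven or eight.

Several ideas are borrowed. The inner product identity of Lemma \ref{iso} is Blagoveshchenskii's \cite{Bla}, and the localization in Section \ref{all} comes from the Boundary Control method \cite{Bel}. First arrival times of plane waves were used for scalar rigidity problems by Oksanen, Rakesh and Salo \cite{ORS}. Section \ref{sec4} uses a rescaling argument in the manner of Simon \cite{Sim}, and exponential weights in the manner of Combes and Thomas \cite{CT}.

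Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec2}, \ref{sec3} and \ref{sec4}, respectively.

\section{Single scattering and injectivity of the linearized map}\label{sec2}

For later use we allow $(\dot\bC,\dot\rho)$ to be a distribution supported in $\overline\Omega$. With $p=\theta/c$, the linearized wave vanishes for $t\ll0$ and solves
\[
(\partial_t^2-L_0)\dot u=-\nabla\cdot\big(\dot\bC(\alpha\odot p)\,\delta(t-p\cdot x)\big)-\dot\rho\,\alpha\,\delta'(t-p\cdot x).
\]
Suppose $\dot u=0$ for $|x|>1$, $t<T$. For $t>1/c_s$, the fields $\nabla\cdot\dot u$ and $\nabla\times\dot u$ solve scalar wave equations with speeds at least $c_s$. Since $T>3/c_s$, Holmgren's theorem shows that they vanish everywhere for $t$ near $(T+1/c_s)/2$. At these times $\dot u$ is harmonic and compactly supported, hence zero. So $\dot u$ has compact support in $\R^3\times\R$.

Fix $\xi\in\R^3$ outside the zero sets of finitely many nonzero polynomials that appear below. Let $\bD$ and $r$ be the Fourier transforms of $\dot\bC$ and $\dot\rho$ at $\xi$, and put $S=\bD(\alpha\odot p)$. The entire function $a(\omega)=i\iint e^{i\omega t-i(\xi+\omega p)\cdot x}\dot u\,dx\,dt$ satisfies
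\[
\big(\omega^2(\Gamma_0(p)-I)+\omega\Gamma_1+\Gamma_0(\xi)\big)a(\omega)=S(\xi+\omega p)-\omega r\alpha,
\]
where $\Gamma_1=2\mu(p\cdot\xi)I+2(1-\mu)\,p\odot\xi$. Hence $a$ is rational, and so it is a polynomial.

The leading coefficient of $a$ lies in $\ker(\Gamma_0(p)-I)$. The compression of $\Gamma_1$ to this kernel is $2c^2(p\cdot\xi)I\neq0$. If $\deg a\ge1$, the coefficient of $\omega^{\deg a+1}$ therefore gives a contradiction. Thus $a$ is constant, and
\begin{equation}\label{lin}
\Gamma_0(p)a=a,\qquad Sp=r\alpha+\Gamma_1a,\qquad S\xi=\Gamma_0(\xi)a .
\end{equation}

\subsection{Send a $P$-wave}
For $(e_1,e_1)$ we have $a=\tau e_1$, and \eqref{lin} reads
\begin{align*}
D_{i111}&=\big(r+(1+\mu)\tau\xi_1\big)\delta_{i1}+(1-\mu)\tau\xi_i,\\
D_{ij11}\xi_j&=\tau\big(\mu|\xi|^2\delta_{i1}+(1-\mu)\xi_1\xi_i\big).
\end{align*}
Computing $D_{i111}\xi_i$ from both lines gives
\begin{equation}\label{linP}
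r\xi_1+\tau(\lambda|\xi|^2+2\mu\xi_1^2)=0 .
\end{equation}

\subsection{Send an $S$-wave}
For $(e_1,e_2)$ put $b=c_sa$. Then $b_1=0$ and
\begin{align}
D_{i112}&=\mu r\delta_{i2}+2\mu\xi_1b_i+(1-\mu)(b\cdot\xi)\delta_{i1},\label{S1}\\
D_{ij12}\xi_j&=\mu|\xi|^2b_i+(1-\mu)(b\cdot\xi)\xi_i.\label{S2}
\end{align}
Computing $D_{i112}\xi_i$ in two ways gives $r\xi_2+2\xi_1\,b\cdot\xi=0$.

\subsection{Determination of the parameters}
The symmetry $D_{1112}=D_{2111}$ gives $b\cdot\xi=\tau\xi_2$, so $r=-2\tau\xi_1$. By \eqref{linP}, $\tau=r=b\cdot\xi=0$.

Our six waves are invariant under cyclic permutation of the indices. So for each $j$ the symmetric matrix $\bD(e_j\otimes e_j)$ annihilates $e_j$ and $\xi$, and it equals $s_j(e_j\times\xi)\otimes(e_j\times\xi)$. The symmetry $D_{jjkk}=D_{kkjj}$ shows that all $s_j$ have the same value $s$. In particular $D_{1112}=D_{2212}=0$ and $D_{3312}=-s\xi_1\xi_2$.

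Write $b=\nu(0,-\xi_3,\xi_2)$. By \eqref{S1}, $D_{1212}=-2\mu\nu\xi_1\xi_3$ and $D_{1312}=2\mu\nu\xi_1\xi_2$. The cases $i=2,3$ of \eqref{S2} then give
\[
D_{2312}=\mu\nu(2\xi_1^2-|\xi|^2),\qquad 2D_{2312}=s\xi_1\xi_3 .
\]
A cyclic permutation of the last identity is $2D_{1312}=s\xi_2\xi_3$. Hence $s\xi_3=4\mu\nu\xi_1$, and the two displayed formulas force $\nu|\xi|^2=0$. So $\nu=s=0$ and $\bD(e_1\odot e_2)=0$. By cyclic symmetry $\bD=0$. This holds for almost every $\xi$, so $(\dot\bC,\dot\rho)=0$.

Finally, given five waves, choose a symmetric matrix $N\ne0$ orthogonal to their five strains $\alpha\odot\theta$. For $0\le\gamma\in C_c^\infty(\Omega)$, all five waves solve \eqref{EW} in the medium $(\bC_0+\gamma N\otimes N,1)$. So five waves are insufficient for both the linearized and the nonlinear problem. Theorem \ref{thm1} is proved.

\section{Rigidity of an anisotropic medium}\label{sec3}

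\subsection{Waves that are not scattered}

\begin{lemma}\label{iso}
Let $U,V$ be the total fields of waves $u_0,v_0$ that are not scattered. Then $U-u_0$ is supported in $\overline\Omega\times[-1/c_s,1/c_s]$. For $f\in C^\infty(\R)$, the field $U^f=\int f(t)\,\partial_tU\,dt$ is smooth and equals $u_0^f=\alpha f(\theta\cdot x/c)$ outside $\Omega$. Moreover,
\begin{gather}
U^1=\alpha,\qquad LU^f=\rho U^{f''},\label{inter}\\
\int_\Omega\rho\,U^f\cdot V^g=\int_\Omega u_0^f\cdot v_0^g,\label{isom}\\
\int_\Omega\rho\,U^f\cdot(a+b\times x)=\int_\Omega u_0^f\cdot(a+b\times x),\qquad a,b\in\R^3.\label{rigid}
\end{gather}
\end{lemma}

\begin{proof}
Convolve all waves in time with a mollifier supported in $[-\eta,\eta]$, keeping their names. They become smooth. Put
\[
I(t,s)=\int_\Omega\big(\rho\,U(t)\cdot V(s)-u_0(t)\cdot v_0(s)\big)dx .
\]
By Green's formula, $(\partial_t^2-\partial_s^2)I=0$ for $t,s<T-\eta$. Also $I=0$ when $\min(t,s)<-1/c_s-\eta$. Hence $I=0$ for $t+s<T-1/c_s-2\eta$.

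Take $V=U$ and apply $\partial_t\partial_s$ at $s=t$. For small $\eta$ we find that $\partial_tU=0$ in $\Omega$ during an interval starting at $1/c_s+\eta$. During that interval $LU=0$ in $\Omega$ and $U=\alpha$ on $\partial\Omega$, so $U=\alpha=u_0$ in $\Omega$. From then on $U=u_0$ everywhere, by uniqueness for the Cauchy problem.

Letting $\eta\to0$ gives the support statement. The data now agree for all times, so $I\equiv0$, which is \eqref{isom}. Locally in $x$ we may take $f$ compactly supported. Then $U^f$ is a time slice of a smooth solution, and \eqref{inter} follows. For \eqref{rigid}, write $f=g''$ and integrate $LU^g\cdot(a+b\times x)$ by parts. Only a boundary term remains, because $a+b\times x$ has zero strain.
\end{proof}

Let $\lambda_1(x,\xi)$ be the largest eigenvalue of $\Gamma/\rho$. Its square root is a norm in $\xi$, since $\rho\lambda_1=\max_{|a|=1}\bC[a\odot\xi,a\odot\xi]$. Let $d$ be the path distance defined by the dual norm. We use two standard facts.

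\begin{enumerate}
\item[(F1)] Supports of solutions of \eqref{EW} propagate with at most unit speed for $d$, forward and backward in time. This is the energy estimate: the energy flux in the direction $\xi$ is at most $\sqrt{\lambda_1}$ times the energy density.
\item[(F2)] On an open set where $\lambda_1$ is simple for all $\xi\ne0$, it is smooth. It is also strongly convex in $\xi$, being touched from below by positive definite quadratic forms. Minimizing curves there are thus Finsler geodesics, and they lift to null bicharacteristics of $\omega^2-\lambda_1$. Along these, $P$ is of real principal type. By \cite[Theorem 4.2]{Den}, if $Pu=0$, such a bicharacteristic is either contained in $\WF(u)$ or disjoint from it.
\end{enumerate}

\subsection{Send one $P$-wave}

\begin{lemma}\label{front}
Suppose that $\lambda_1$ is everywhere simple and that $(\theta,\theta)$ is not scattered. Then $U=\theta H(t-\tau(x))$, where $\tau$ is smooth and equals $\theta\cdot x$ outside $\Omega$. The matrix $\sigma=\bC(\theta\odot\nabla\tau)$ satisfies
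\begin{equation}\label{exact}
\nabla\cdot\sigma=0,\qquad\sigma\nabla\tau=\rho\,\theta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $R>1/c_s$ and let $K_\pm=\{\pm\theta\cdot x\ge R\}$. Suppose that $\ell=d(K_-,K_+)<2R$. Curves missing $\Omega$ have length at least $2R$, so the distance is attained by a geodesic. This geodesic leaves $\partial K_-$ in the direction $\theta$. Started at time $-R$, it lifts to a bicharacteristic that begins in $\WF(u_0)$. By (F2), $U$ is singular at a point of $\partial K_+$ at time $\ell-R<R$. This is impossible, since $U=u_0$ outside $\Omega$. Hence $\ell\ge2R$.

The Cauchy data of $U$ at time $-R$ are supported in $K_-$. Those of $U-\theta$ at time $R$ are supported in $K_+$. By (F1), for $x\in\Omega$,
\[
U=0\ \text{ if }\ t<\tau(x):=d(x,K_-)-R,\qquad U=\theta\ \text{ if }\ t>R-d(x,K_+).
\]
Since $\ell\ge2R$, we have $R-d(x,K_+)\le\tau(x)$. As $U$ is a function, $U=\theta H(t-\tau)$. Thus $U^f=\theta f(\tau)$, and the choice $f(t)=t$ shows that $\tau$ is smooth. Finally, \eqref{inter} with $f=t$ and $f=t^2$ gives \eqref{exact}.
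\end{proof}

\subsection{Send seven $P$-waves}

\begin{proposition}\label{seven}
Under assumption \textup{(b)} of Theorem \ref{thm2}, $\rho=1$ and $\bC=\bC_\beta$ for some $\beta\in C_c^\infty(\Omega)$.
\end{proposition}

\begin{proof}
Let $\theta_1,\dots,\theta_4$ lie in the plane $x_3=0$, and let $\tau_j$ be given by Lemma \ref{front}.

\emph{Step 1: all coplanar directions.} For $j,k\le4$ we have $\theta_j\cdot\theta_k\neq0$, so \eqref{isom} gives $\int_\Omega\rho\tau_j\tau_k=\int_\Omega(\theta_j\cdot x)(\theta_k\cdot x)$. If $\sum_{j\le4}a_j\theta_j=0$, then $\int_\Omega\rho(\sum a_j\tau_j)^2=0$. Hence $\tau_j=\theta_j\cdot z$ for a smooth map $z=(z_1,z_2)$, equal to $(x_1,x_2)$ outside $\Omega$.

For $\theta\in\mathbb C^2\times\{0\}$ put $z_\theta=\theta\cdot z$ and $\sigma_\theta=\bC(\theta\odot\nabla z_\theta)$. Then
\begin{equation}\label{plane}
\nabla\cdot\sigma_\theta=0,\qquad\sigma_\theta\nabla z_\theta=\rho(\theta\cdot\theta)\theta .
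\end{equation}
Indeed, these are identities between binary forms of degree at most three, and they hold in four distinct directions.

By \eqref{plane}, $\nabla z_\theta\ne0$ for real $\theta\ne0$. So $z$ is a proper submersion from the slab $|x_3|\le1$ to $\R^2$, and it is also a submersion on the boundary of the slab. By Ehresmann's theorem every fibre is an arc joining the two faces, since this is true over distant points. The fibres are the trajectories of $Y=\nabla z_1\times\nabla z_2$. Define $s$ by $Y\cdot\nabla s=1$, with $s=x_3$ for $x_3\le-1$. Then $(z_1,z_2,s)$ is a global coordinate system with Jacobian one.

\emph{Step 2: $z=(x_1,x_2)$.} Put $\zeta=e_1+ie_2$, $w=z_1+iz_2$ and $\sigma=\sigma_\zeta$. Since $\zeta\cdot\zeta=0$, we have $\sigma\nabla w=0$. Differentiate the identity
\[
\bC[\theta\odot\nabla z_\theta,\theta\odot\nabla z_\theta]=\rho(\theta\cdot\theta)^2
\]
at $\theta=\zeta$ in the direction $\bar\zeta$. This gives $\sigma\zeta\cdot\nabla\bar w=-\bar\zeta\cdot\sigma\nabla w=0$. The vector field $\sigma\zeta$ therefore annihilates $w$ and $\bar w$, so it is a multiple of $\partial_s$. It is divergence free, and it vanishes for $s\le-1$, where $\sigma=2\mu\,\zeta\otimes\zeta$. Hence $\sigma\zeta=0$.

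Now consider the divergence free vector field $J=\sigma\bar\zeta$. It satisfies
\[
Jw=0,\qquad J(x_1+ix_2)=\bar\zeta\cdot\sigma\zeta=0,\qquad
m:=J\bar w=\bC[\zeta\odot\nabla w,\bar\zeta\odot\nabla\bar w].
\]
The function $m$ is real and bounded below by a positive constant. We can write $J=m\partial_{\bar w}+b\partial_s$, where $\partial_{\bar w}m+\partial_sb=0$, and $b=0$ for $s\le-1$.

The real function $\psi=\int_{-1}^sm\,ds'$ satisfies $\partial_{\bar w}\psi=-b$, so $J\psi=0$. Thus $(w,\psi)$ are global coordinates in which $J=m\partial_{\bar w}$. In these coordinates $w-(x_1+ix_2)$ is holomorphic in $w$ and compactly supported, so it is zero.

Now \eqref{plane} gives $\sigma_{e_1}e_1=\rho e_1$. Taking the divergence, we get $\partial_1\rho=0$. Hence $\rho=1$.

\emph{Step 3: the other three directions.} Let $j\ge5$, $X=\tau_j-\theta_j\cdot x$ and $M=\int Xx\,dx$. At least three of $\theta_1,\dots,\theta_4$ are not orthogonal to $\theta_j$. Pairing with these waves in \eqref{isom} gives $M\parallel e_3$. On the other hand, \eqref{rigid} gives $M\parallel\theta_j$. So $M=0$. Pairing the wave $j$ with itself gives $\int X^2=-2\theta_j\cdot M=0$.

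\emph{Step 4: the tensor.} We now have $\tau_j=\theta_j\cdot x$ for all $j$. Let $\bD$ be the Fourier transform of $\bC-\bC_0$ at a generic $\xi$. By \eqref{exact}, $\bD(\theta_j\otimes\theta_j)$ annihilates $\theta_j$ and $\xi$. So it equals $s_j(\theta_j\times\xi)\otimes(\theta_j\times\xi)$, and the symmetry of $\bD$ makes all $s_j$ equal to one number $s(\xi)$. The seven matrices $\theta_j\otimes\theta_j$ span the symmetric matrices. Hence
\[
\bD[E,F]=\epsilon_{ikm}\epsilon_{j\ell n}E_{ij}F_{k\ell}\,s(\xi)\xi_m\xi_n .
\]
The entries of $s\,\xi\otimes\xi$ are fixed linear combinations of those of $\bD$. So $s\,\xi\otimes\xi$ is the Fourier transform of a symmetric matrix field in $C_c^\infty(\Omega)$ whose rows are curl free. Such a field is $\nabla^2\beta$ with $\beta\in C_c^\infty(\Omega)$.
\end{proof}

Conversely, $(\bC_\beta-\bC_0)(\theta\otimes\theta)$ is divergence free and annihilates $\theta$. So every incident $P$-wave is an exact solution in the medium $(\bC_\beta,1)$.

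\subsection{Send one $S$-wave}\label{Swave}
We show that $\beta=0$ if $(\bC_\beta,1)$ does not scatter some $S$-wave. Choose coordinates in which that wave is $(e_1,e_2)$. Let $p=x_1^2e_2$ and $q=U^f$ with $f=\mu t^2$. Then $w=q-p$ is supported in $\overline\Omega$. By \eqref{inter} and \eqref{rigid},
\[
Lq=2\mu e_2=L_0p,\qquad\int w\cdot e_2=0 .
\]
Write $\mathcal E(u,v)=\int_\Omega\bC_\beta[\eps(u),\eps(v)]$, and $\mathcal E_0$ for the same form with $\bC_0$. Green's formula gives $\mathcal E(q,w)=0$ and $\mathcal E(q,p)=\mathcal E_0(p,p)$. For $E=e_1\odot e_2$ we have $\eps(p)=2x_1E$ and $(\bC_\beta-\bC_0)[E,E]=-\frac12\partial_3^2\beta$. Therefore
\[
\mathcal E(w,w)=\mathcal E(p,p)-\mathcal E_0(p,p)=-2\int x_1^2\,\partial_3^2\beta=0 .
\]
So $w=0$, and hence $\nabla\cdot\big(x_1(\bC_\beta-\bC_0)E\big)=0$. As $(\bC_\beta-\bC_0)E$ is divergence free, the second component of this equation reads $\partial_3^2\beta=0$. Thus $\beta=0$, and Theorem \ref{thm2}(b) is proved.

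\subsection{Send $P$-waves from all directions}\label{all}
Assume (a). For large $s>0$, the Laplace transform in time of $U-u_0$ is
\[
s^{-1}(s^2\rho-L)^{-1}\big(L-L_0-s^2(\rho-1)\big)\theta e^{-s\theta\cdot x}.
\]
This is analytic in $\theta\in\mathbb S^2$. By Lemma \ref{iso} it vanishes outside $\Omega$ for an open set of $\theta$, and therefore for all $\theta$. So no $P$-wave is scattered. We shall prove that everywhere
\begin{equation}\label{long}
\Gamma(x,\xi)\xi=\rho|\xi|^2\xi\qquad\text{for all }\xi .
\end{equation}
By the next lemma, this reduces (a) to (b).

\begin{lemma}\label{alg}
Suppose that \eqref{long} holds at a point. Then at that point $\lambda_1=|\xi|^2$ is simple. Moreover, the only real matrices $Q$ with
\begin{equation}\label{Qeq}
\bC[\theta\otimes\theta,\ u\odot Q\theta-\theta\odot Qu]=0\qquad\text{for all }\theta,u
\end{equation}
are the multiples of $I$.
\end{lemma}

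\begin{proof}
Let $\theta,u$ be orthonormal and put $\sigma=\bC(\theta\otimes\theta)$. We have $\bC[\xi\otimes\xi,\xi\otimes\xi]=\rho|\xi|^4$. The Cauchy--Schwarz inequality for $\bC$ gives $|u\cdot\sigma u|<\rho$. Taking $\xi=\theta+su$ and comparing coefficients of $s^2$, we get
\[
u\cdot\Gamma(\theta)u=\tfrac12(\rho-u\cdot\sigma u)<\rho .
\]
This proves the first claim.

Since $\sigma\theta=\rho\theta$, equation \eqref{Qeq} says that $\sigma Q\theta=\rho Q^{\mathsf T}\theta$. Let $\pi$ be the projection onto $\theta^\perp$. On that plane $\sigma$ has norm less than $\rho$. So $|\pi Q^{\mathsf T}\theta|\le|\pi Q\theta|$, with strict inequality unless $\pi Q\theta=0$. But the squares of the two sides have the same integral over $\mathbb S^2$. Hence $\pi Q\theta=0$ for all $\theta$, and $Q$ is scalar.
\end{proof}

For $\phi\in C_c^\infty(\R^3)$, Radon inversion gives $\nabla\phi=\int_{\mathbb S^2}\theta f_\theta(\theta\cdot x)\,d\theta$, where $f_\theta$ is $-1/(8\pi^2)$ times the third derivative of the Radon transform of $\phi$. Define $\cW\phi=\int U_\theta^{f_\theta}d\theta$. By Lemma \ref{iso}, $\cW\phi$ is smooth and equals $\nabla\phi$ outside $\Omega$, and
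\begin{equation}\label{W}
L\cW\phi=\rho\,\cW\Delta\phi,\qquad\int\rho\,\cW\phi\cdot\cW\phi'=\int\nabla\phi\cdot\nabla\phi' .
\end{equation}

Call an open set $O$ \emph{good} if \eqref{long} holds in $O$ and, for some smooth vector field $b$ on $O$,
\[
\cW\phi=\mathcal D\phi:=\rho^{-1/2}\nabla\phi+b\phi\qquad\text{for }\phi\in C_c^\infty(O).
\]
A union of good sets is good, by a partition of unity. The set $\{|x|>1\}$ is good by \eqref{W}. Let $O=\{|x|>r\}$ be good, with $r\geq0$ minimal. If $r=0$ we are done. So suppose $r>0$, and fix $p\in\partial O$. We show that $p$ has a good neighbourhood. By compactness of $\partial O$, this contradicts the choice of $r$.

By Lemma \ref{alg}, $\lambda_1$ is simple near $p$. Choose a small ball $N$ about $p$ such that any two of its points are joined by a minimizing geodesic in the region where $\lambda_1$ is simple, and such that $d$ is smooth on $N\times N$ off the diagonal.

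\emph{Step 1: $d(y,y')=|y-y'|$ for $y,y'\in N\cap O$.} Let $\phi=\cos(t\sqrt{-\Delta})\delta_y$, and let $u$ solve \eqref{EW} with Cauchy data $(\mathcal D\delta_y,0)$. If $\delta_y$ is mollified, then $u=\cW\phi$. Pairing with $\cW\phi'=\mathcal D\phi'$ in \eqref{W} and passing to the limit, we get
\[
\mathcal D^*u:=-\nabla\cdot(\rho^{1/2}u)+\rho\,b\cdot u=-\Delta\phi\qquad\text{in }O\times\R .
\]
Over $O$, at covectors with $\omega^2=|\xi|^2$, the symbol of $P$ has kernel $\mathbb C\xi$. The symbol of $\mathcal D^*$ is injective on this kernel. So such a covector is in $\WF(u)$ if and only if it is in $\WF(\phi)$.

A minimizing geodesic from $y$ to $y'$ begins as a straight ray. Its lift therefore begins in $\WF(\phi)$, and it stays in $\WF(u)$ by (F2). So $\phi$ is singular at $y'$ at time $d(y,y')$, and this time must be $|y-y'|$.

\emph{Step 2: if $y\in O$ and $\phi\in C_c^\infty(B(y,R))$, then $\cW\phi$ is supported in $\{d(\cdot,y)\le R\}$.} Let $\eta$ be small. Consider solutions of $(\partial_t^2-\Delta)\varphi=g$ with zero initial data and $g\in C_c^\infty(B(y,\eta)\times(0,R))$.

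We claim that $\phi$ is an $H^1$ limit of the states $\varphi(R)$. Suppose $k\in H^{-1}$ annihilates all of them. The solution of the wave equation with data $(0,k)$ at time $R$ is odd about that time, and it vanishes in $B(y,\eta)\times(0,2R)$. By Holmgren's theorem $k=0$ in $B(y,R)$. The claim follows from the Hahn--Banach theorem.

Now $P\cW\varphi=\rho\,\mathcal Dg$. By (F1), $\cW\varphi(R)$ is supported within $d$-distance $R$ of $B(y,\eta)$. It remains to use the continuity of $\cW\colon H^1\to L^2$ and to let $\eta\to0$.

\emph{Step 3: $\cW$ is local near $p$.} Put
\[
Z(z)=\{x:\ d(x,y)\le|z-y|\ \text{ for all }y\in\overline O\}.
\]
Step 2 and a partition of unity give $\supp\cW\phi\subset\bigcup_{z\in\supp\phi}Z(z)$.

Choose three linearly independent lines through $p$ that are nearly tangent to $\partial O$. On each, take $y_k\in N\cap O$ such that the line also meets $N\cap O$ on the other side of $p$. For $z$ near $p$, the ray from $y_k$ through $z$ reaches a point $y_k'\in N\cap O$ beyond $z$. If $x\in Z(z)$, Step 1 gives
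\[
|y_k-y_k'|\le d(y_k,x)+d(x,y_k')\le|y_k-z|+|z-y_k'|=|y_k-y_k'| .
\]
So $d(x,y_k)=|z-y_k|$ for $k=1,2,3$. Also $d(x,p)\le|z-p|$, so $x$ is near $p$.

The functions $|\cdot-y_k|$ are coordinates near $p$. So are the functions $d(\cdot,y_k)$, which agree with them on $N\cap O$. Hence $z=\Psi(x)$ for a local diffeomorphism $\Psi$ that equals the identity on $O$ near $p$.

It follows that $\phi\mapsto(\cW\phi)\circ\Psi^{-1}$ does not increase supports near $p$. By Peetre's theorem \cite{Pee}, such a linear map is locally a differential operator with smooth coefficients. By \eqref{W} its order is at most one. Thus, for $\phi$ supported near $p$,
\[
\cW\phi=A\,(\nabla\phi)\circ\Psi+b\,\phi\circ\Psi
\]
with a smooth real matrix $A$ and a smooth vector $b$.

\emph{Step 4: $\Psi$ is the identity.} Testing \eqref{W} with rapidly oscillating $\phi$ gives
\begin{equation}\label{symb}
\rho A^{\mathsf T}A=(\det\Psi')I,\qquad\Gamma(\Psi'^{\mathsf T}\eta)A\eta=\rho|\eta|^2A\eta .
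\end{equation}
Put $G=\Psi'^{\mathsf T}A^{-1}$, which is scalar at $p$. Then, for some function $\kappa$,
\[
\bC[\theta\odot G\theta,u\odot G\theta]=\kappa|\theta|^2\,\theta\cdot u\qquad\text{for all }\theta,u .
\]
Set $u=\theta$, differentiate in $\theta$, and compare the result with the original identity. We find that $Q=G$ solves the linear system
\[
\bC[\theta\odot G\theta,\ u\odot Q\theta-\theta\odot Qu]=0\qquad\text{for all }\theta,u .
\]
Scalar matrices always solve this system. At $p$ they are its only solutions, by Lemma \ref{alg}. The dimension of the solution space is upper semicontinuous, so $G$ is scalar near $p$.

By \eqref{symb}, $\Psi$ is then conformal, and so it is analytic by Liouville's theorem. Being the identity on an open set, it is the identity near $p$. Now \eqref{symb} gives $A=\rho^{-1/2}I$ and \eqref{long}. So $p$ has a good neighbourhood, and Theorem \ref{thm2} is proved.

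\section{Injectivity of the nonlinear map near the background}\label{sec4}

Set $T_0=8/c_s$, $R_0=4+2T_0$, $T_1=T_0+(R_0+2)/c_s$ and $T=2T_1$.

\subsection{An integral identity}

\begin{lemma}\label{ident}
Let $(\bC,\rho)$ and $(\bC',\rho')$ have the same data. Let $v$ be a smooth background solution whose Cauchy data at $-T_0$ are supported in $B(0,R_0)$. Let $Pu=0$ with $u=v$ for $t\le-T_1$. Let $u'$ be a smooth solution of $P'u'=0$ whose Cauchy data at $T_0$ vanish in $\Omega$. Then
\[
\int_{-T_1}^{T_0}\!\!\int(\bC'-\bC)[\eps(u),\eps(u')]+(\rho'-\rho)\,\partial_t^2u\cdot u'\,dx\,dt=0 .
\]
\end{lemma}

\begin{proof}
The components of the Radon transform of $v$ along $\theta$ and across $\theta$ solve one-dimensional wave equations. By Radon inversion, $v$ is a superposition of $P$- and $S$-waves $\alpha f(t-\theta\cdot x/c)$ with $\supp f\subset\{|s|\le T_0+R_0/c_s\}$.

The same superposition of total fields gives $u$ in the first medium, and a solution $\tilde u$ in the second. The difference $w=u-\tilde u$ vanishes for $t\le-T_1$. It is supported in $\overline\Omega$ for $t\le T_0$, and $P'w=(P'-P)u$. Multiply this equation by $u'$ and integrate by parts.
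\end{proof}

\subsection{The single scattering symbol}
Let $k\ne k'$ be real, and let $\Gamma_0(k)a=\omega^2a$ and $\Gamma_0(k')a'=\omega^2a'$ with $\omega>0$. For a tensor $\bD$ with the elastic symmetries and a scalar $r$, put
\begin{equation}\label{Born}
\mathcal B(k,a,k',a')(\bD,r)=\bD[a\odot k,a'\odot k']-\omega^2r\,a\cdot a' .
\end{equation}

\begin{lemma}\label{span}
For each $\xi\ne0$, the functionals \eqref{Born} with $k-k'=\xi$ have no common zero $(\bD,r)\ne0$.
\end{lemma}

\begin{proof}
We may take $\xi=2e_3$. Let $e_1,e_2$ be any orthonormal basis of $e_3^\perp$, and put $k=(s,0,1)$, $k'=(s,0,-1)$. Choose $(a,a')$ in turn to be $(k,k')$, then $(e_2,e_2)$, then $((1,0,-s),(1,0,s))$. A common zero satisfies, for all real $s$,
\begin{align*}
s^4D_{1111}+2s^2(D_{1133}-2D_{1313})+D_{3333}&=r(s^4-1),\\
s^2D_{1212}-D_{2323}&=\mu r(s^2+1),\\
s^2(D_{1111}-2D_{1133}+D_{3333})-(1-s^2)^2D_{1313}&=\mu r(1-s^4).
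\end{align*}
The coefficients of $1$ and $s^4$ in the last line give $r=D_{1313}=0$. Then $D_{1111}=D_{1212}=D_{1133}=D_{3333}=0$. This holds in every basis $e_1,e_2$. So all components in which the index $3$ occurs an even number of times vanish.

The choice $a=e_2$, $a'=(1,0,s)$ now gives $D_{1213}=0$ and $D_{1123}=D_{2333}$. A $P$-wave and an $S$-wave with $k,k'$ parallel to $e_3$ give $D_{2333}=0$. Finally, differentiating $D_{1123}=0$ under rotations of the basis gives $D_{1113}=2D_{1223}$. This vanishes, as we see by exchanging $e_1$ and $e_2$ in $D_{1213}=0$. Hence $\bD=0$.
\end{proof}

\subsection{Send a wave packet}
An anisotropic perturbation splits the two $S$-modes, and they may cross, so we avoid geometrical optics. Fix $k\ne0$ and $c\in\{1,c_s\}$, and put $v=ck/|k|$. A \emph{packet of width $\eta$} is a background solution
\[
z(x,t)=\int e^{i(x\cdot\xi-ct|\xi|)}a(\xi)\,d\xi,\qquad a\in C_c^\infty(B(k,\eta)),\quad\Gamma_0(\xi)a=c^2|\xi|^2a .
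\]

\begin{lemma}\label{packet}
Let $(\bC_n,\rho_n)\to(\bC_0,1)$ in $C^\infty$, $h_n\to0$, $y_n\in\R^3$ and $\kappa>0$. There is $\eta>0$ such that, for every packet $z$ of width $\eta$, there are solutions $u_n$ in these media with the following properties. Put $z_n(x,t)=u_n(y_n+h_nx,h_nt)$. For every derivative $\partial^\gamma$ in $(x,t)$, the functions $\partial^\gamma z_n(t)$ are bounded in $L^2$ uniformly in $n$ and $t$, and they converge in $L^2$ to $\partial^\gamma z(t)$ for each $t$. For every $M$,
\begin{equation}\label{cone}
\|\partial^\gamma z_n(t)\|_{L^2(|x-tv|>\kappa|t|)}\le C_{\gamma,M}(1+|t|)^{-M},\qquad|t|\le T_1/h_n .
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $n$; the symbol $o(1)$ refers to $n\to\infty$. Let $\cL$ be the self-adjoint operator $-\rho^{-1/2}L\rho^{-1/2}$ with its coefficients evaluated at $y+hx$. Write $D=-i\nabla$.

We use the semiclassical functional calculus \cite[Chapter 8]{DS}, whose proof applies equally to Hermitian matrix symbols. For $\psi\in C_c^\infty(\R)$, the operator $\psi(\cL)$ has a symbol expansion in powers of $h$, with leading term $\psi(\Gamma/\rho)$. The later terms vanish for large $\xi$ and wherever the coefficients are locally constant. All bounds are uniform on bounded sets of media. So for each $N$,
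\begin{equation}\label{FC}
\psi(\cL)=\psi(\Gamma_0(D))+p(y+hx,D)+O_{L^2\to L^2}(h^N),
\end{equation}
where $p$ has support in a fixed compact set and $p\to0$ in $C^\infty$.

\emph{Step 1: an almost scalar generator.} Choose real $\varphi,\chi\in C_c^\infty(0,\infty)$ such that $\varphi=1$ near $c^2|k|^2$ and $\chi=1$ on $\supp\varphi$, with $\chi=0$ near the other eigenvalue of $\Gamma_0(k)$. Choose a real $b\in C_c^\infty(\R^3)$ equal to $c|\xi|$ near $k$. The bounded self-adjoint operator
\[
\mathcal H=\chi(\cL)^2\cL^{1/2}+(1-\chi(\cL))\,b(D)\,(1-\chi(\cL))
\]
agrees with $\cL^{1/2}$ on the spectral subspace of $\supp\varphi$. By \eqref{FC} and the composition formula,
\[
\mathcal H=b_0(D)+p(y+hx,D)+O(h^N),
\]
with a new $p$ of the same kind. Here $b_0(\xi)=c|\xi|I$ near $k$. Put
\[
w(t)=e^{-it\mathcal H}\varphi(\cL)z(0)=e^{-it\sqrt{\cL}}\varphi(\cL)z(0),\qquad z_n=\rho^{-1/2}w .
\]
Then $z_n$ solves the rescaled equation. By ellipticity, $w$ is bounded in every $H^s$. For small $\eta$, $w(t)\to z(t)$ in $L^2$, and hence in every $H^s$.

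Time derivatives of $w$ have the same form with a different $\varphi$, and the estimates below apply to them too. Space derivatives are handled by interpolation, after halving $\kappa$. So it suffices to prove \eqref{cone} for $w$. We shall use the inequality
\begin{equation}\label{elem}
e^{\Lambda\min(1,s)}-1\le2\Lambda s+e^\Lambda\mathbf 1_{\{\Lambda s>1\}},\qquad\Lambda,s\geq0 .
\end{equation}

\emph{Step 2: localization in frequency.} Let $g(\xi)=\min\big(1,\operatorname{dist}(\xi,B(k,\eta))/\eta\big)$. Put $\Lambda=M\log(1/h)$ and $G=e^{\Lambda g(D)}$. Write
\[
p(y+hx,D)=\int e^{i\zeta\cdot(y+hx)}\hat p(\zeta,D)\,d\zeta .
\]
Taking $N=M+2$, and using \eqref{elem} and the rapid decay of $\hat p$, we get
\[
\|G\mathcal HG^{-1}-\mathcal H\|\le\int\sup_\xi|\hat p(\zeta,\xi)|\big(e^{\Lambda\min(1,h|\zeta|/\eta)}-1\big)d\zeta+O(h^2)=o(h\Lambda).
\]
The same estimate for $\varphi(\cL)$, together with $Gz(0)=z(0)$, gives $\|Gw(0)\|\le C$. Since $\mathcal H$ is self-adjoint, Gronwall's inequality yields $\|Gw(t)\|\le Ce^{o(\Lambda)}\le Ch^{-1}$ for $|t|\le T_1/h$. As $M$ is arbitrary, the part of $w$ with frequencies outside $B(k,2\eta)$ is $O(h^\infty)$. By interpolation this holds in every $H^s$. The same is true of $\partial_tw$.

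\emph{Step 3: localization in space.} Let $\chi_\eta(\xi)=\chi_1((\xi-k)/\eta)$, where $\chi_1\in C_c^\infty(B(0,3))$ is real and equals $1$ on $B(0,2)$. By Step 2,
\[
i(\partial_t+v\cdot\nabla)w=Qw+O(h^\infty),\qquad Q=\chi_\eta(D)(\mathcal H-v\cdot D)\chi_\eta(D).
\]
The operator $Q$ is self-adjoint. Up to an operator of norm $O(h^N)$, its kernel is bounded by
\[
K(x-x')+o(1)(1+|x-x'|)^{-N},
\]
where $K$ is the modulus of the inverse Fourier transform of $\chi_\eta^2\,(c|\xi|-v\cdot\xi)$. The function $c|\xi|-v\cdot\xi$ vanishes to second order at $k$. By scaling, $\int|x|K\,dx\le C_0\eta$, with $C_0$ independent of $\eta$. Fix $\eta$ so that also $6C_0\eta\le\kappa$.

Given $3\le t_0\le T_1/h$, redefine
\[
\Lambda=2M\log t_0,\qquad G=\exp\Big(\Lambda\min\big(1,|x-tv|/(\kappa t_0)\big)\Big).
\]
This weight commutes with $\partial_t+v\cdot\nabla$. Schur's test and \eqref{elem}, with $N$ large, give for large $n$
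\[
\|GQG^{-1}-Q\|\le\frac{3C_0\eta\Lambda/\kappa+C_M}{t_0}\le\frac{\Lambda/2+C_M}{t_0}.
\]
At $t=0$ we have $G\le\min\big(e^\Lambda,(1+|x|/\kappa)^{2M}\big)$. So $\|Gw(0)\|\le C_M$ by \eqref{FC}. Gronwall's inequality now gives $\|Gw(t_0)\|\le C_Me^{\Lambda/2}$. Since $G=e^\Lambda$ for $|x-t_0v|>\kappa t_0$, this is \eqref{cone} at $t=t_0$. Negative times are treated in the same way. For bounded times, and for finitely many $n$, the estimate is trivial.
\end{proof}

\subsection{The nonlinear map}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose the theorem fails. Then there are pairs of distinct media $(\bC_n,\rho_n)$, $(\bC_n',\rho_n')$ with equal data, both converging to $(\bC_0,1)$ in $C^\infty$. Put
\[
\delta_n=(\bC_n'-\bC_n,\rho_n'-\rho_n),\qquad N_n=\sup_{0<h\le1}h\,\|e^{h^2\Delta}\delta_n\|_{L^\infty}>0 .
\]
Choose $h_n$ and $y_n$ with $h_n|e^{h_n^2\Delta}\delta_n(y_n)|\ge N_n/2$, and set
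\[
f_n(x)=h_nN_n^{-1}\delta_n(y_n+h_nx).
\]
Then
\begin{equation}\label{norm}
|e^\Delta f_n(0)|\ge\tfrac12,\qquad\|e^{s^2\Delta}f_n\|_{L^\infty}\le1/s\quad\text{for }0<s\le1/h_n .
\end{equation}
Hence $g_n=(1-\Delta)^{-1}f_n=\int_0^\infty e^{-t}e^{t\Delta}f_n\,dt$ is bounded in $L^\infty$. Along a subsequence, $g_n\to g$ weak-$*$, and $h_n$ converges. By \eqref{norm}, $f=(1-\Delta)g$ is not zero. The decay of the heat kernel also shows that $\operatorname{dist}(y_n,\Omega)=O(h_n)$.

\emph{Case 1: $\lim h_n>0$.} Along a subsequence, $\delta_n/N_n$ converges weakly in $H^{-2}$ to some $\delta\ne0$ supported in $\overline\Omega$. Mollify an incident wave in time, and let $U_n,U_n'$ be its total fields. The function $w_n=(U_n'-U_n)/N_n$ solves
\[
P_n'w_n=N_n^{-1}(P_n-P_n')U_n,
\]
and $U_n\to u_0$ locally in $C^\infty$. By energy estimates in negative Sobolev spaces, $w_n$ converges as a distribution to the linearized wave of $\delta$. So the linearized data of $\delta$ vanish for $|x|>1$, $t<T$. Section \ref{sec2} gives $\delta=0$, a contradiction.

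\emph{Case 2: $h_n\to0$.} We may assume $|y_n|\le2$. Let $k\ne k'$ with $c|k|=c'|k'|$. The corresponding velocities $v,v'$ are different. Take $\kappa<\frac12\min(|v-v'|,c_s)$. Apply Lemma \ref{packet} to a sufficiently narrow packet $z$ at $(k,c)$ in the first sequence of media, and to one, $z'$, at $(k',c')$ in the second.

By \eqref{cone}, $u_n$ and $u_n'$ are $O(h_n^\infty)$ in $B(0,2)$ for $T_0\le|t|\le T_1$. They are also $O(h_n^\infty)$ outside $B(0,R_0-1)$ at $t=\pm T_0$. These bounds hold in all Sobolev norms.

Cut off the Cauchy data of $u_n$ at $-T_0$ to $B(0,R_0)$, and let $v_n$ be the background solution with these data. On $[-T_1,-T_0]$, the function $u_n$ solves the background equation up to $O(h_n^\infty)$, so it differs from $v_n$ by $O(h_n^\infty)$. Likewise, we can remove the Cauchy data of $u_n'$ at $T_0$ in $\Omega$ at the cost of $O(h_n^\infty)$. Thus Lemma \ref{ident} applies to solutions that differ from $u_n$ and $\overline{u_n'}$ by $O(h_n^\infty)$ on $[-T_1,T_0]$.

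The $f_n$ are bounded as functionals on $W^{2,1}$. Rescaling the identity therefore gives
\[
\langle f_n,\Phi_n\rangle\to0,\qquad
\Phi_n=\int_{-T_1/h_n}^{T_0/h_n}\big(\eps(z_n)\otimes\eps(\overline{z_n'}),\ \partial_t^2z_n\cdot\overline{z_n'}\big)\,dt .
\]
For $t\neq0$ the balls $|x-tv|\le\kappa|t|$ and $|x-tv'|\le\kappa|t|$ are disjoint. By \eqref{cone}, the integrand is $O((1+|t|)^{-2})$ in $W^{2,1}$, uniformly in $n$. So $\Phi_n\to\Phi$ in $W^{2,1}$, where $\Phi$ is the same integral for $z,z'$ over all $t\in\R$. Hence $\langle f,\Phi\rangle=0$.

Let $a,a'$ be the amplitudes of $z,z'$. Then $\Phi=\int e^{ix\cdot\xi}m(\xi)\,d\xi$, where, as a functional on pairs $(\bD,r)$,
\[
m(\xi)=2\pi\int\delta\big(c|\ell|-c'|\ell-\xi|\big)\,\mathcal B\big(\ell,a(\ell),\ell-\xi,\overline{a'(\ell-\xi)}\big)\,d\ell .
\]
Since $v\ne v'$, the function $m$ is smooth and compactly supported. Translates of packets are packets, so $f$ annihilates all translates of $\Phi$. This means that $m(\xi)\hat f(-\xi)=0$ as a distribution.

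As the supports of $a,a'$ shrink, multiples of $m(k-k')$ approximate any prescribed functional \eqref{Born} at $k,k'$. By Lemma \ref{span}, near any $\xi\ne0$ we can therefore find $22$ such functions $m$ that are pointwise linearly independent. Hence $\hat f$ is supported at the origin, and $f$ is a polynomial. But \eqref{norm} gives $\|e^{s^2\Delta}f\|_{L^\infty}\le1/s$ for all $s>0$. So $f=0$, a contradiction.
\end{proof}

\end{document}
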